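\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\area}{{\rm area}}
\newcommand{\Cal}{{\rm Cal}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\sms}{\smallsetminus}
\newcommand{\ol}{\overline}
\newtheorem{Defi}{Definition}[section]
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Thm}[Defi]{Theorem}

\begin{document}
\title{Conservation laws on Veech surfaces and
Teichm\"uller curves in the principal stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every integrable moment of the conjugate eigenforms of a
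Veech surface is, once normalised, constant along the Teichm\"uller
curve. This gives equations between the cylinders in different
periodic directions, for trace fields of any degree. We deduce that in
each genus the principal stratum contains only finitely many
non-arithmetic Teichm\"uller curves. More generally, in each genus all
but finitely many non-arithmetic curves have conjugate Lyapunov exponent
at most $1/3$, and this bound is sharp.
\newline
For algebraically primitive surfaces we also prove an area law. It is a
torsion condition that remains meaningful when there is only one zero.
\end{abstract}
\maketitle

\section*{Introduction}

Let $(X^0,\omega^0)$ be a Veech surface of genus $g$ with trace field
$K$. The surface and its Teichm\"uller curve are {\em non-arithmetic} if
$K\neq\QQ$, and {\em algebraically primitive} if $[K:\QQ]=g$. M\"oller
proved in \cite{Mo06b} that differences of zeros of $\omega^0$ are
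torsion in the factor of the Jacobian with real multiplication by $K$.
This led him to expect few Teichm\"uller curves in strata with many zeros,
above all in the principal stratum $\Omega M_g(1,\ldots,1)$.

In genus two McMullen confirmed this: the decagon is the only
non-arithmetic example (\cite{Mc06}). Bainbridge, Habegger and M\"oller
proved finiteness for algebraically primitive curves in genus three
(\cite{BHM16}). Eskin, Filip and Wright proved it in each genus for
$[K:\QQ]\geq 3$ (\cite{EFW18}). For quadratic $K$ finiteness fails in
general, and new infinite families are still being found
(\cite{EMMW20}, \cite{Ref26}). We show that none of them can lie in a
principal stratum:
\par\smallskip
{\bf Corollary \ref{principal}:} {\em For every $g\geq 2$ the stratum
$\Omega M_g(1,\ldots,1)$ contains only finitely many non-arithmetic
Teichm\"uller curves.}
\par\smallskip
This is a special case of a restriction on infinite families in all strata.
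\par\smallskip
{\bf Theorem \ref{finite}:} {\em In each genus, all but finitely many
non-arithmetic Teichm\"uller curves have the following property. The
trace field is quadratic, and $\omega$ has a zero of some order $m$ at which
the conjugate eigenform generically vanishes to order at most $(m-2)/3$.
In particular the conjugate Lyapunov exponent is at most $1/3$.}
\par\smallskip
The infinitely many curves in $\Omega M_2(2)$ have exponent exactly $1/3$.

Both statements come from our main result, which applies to each
individual Veech surface. An embedding $\sigma:K\to\RR$ determines an
eigenform $\omega^\sigma$ on every surface of the Teichm\"uller disc.
Write $I(F)$ for the mean of a function $F$ with respect to flat area.
\par\smallskip
{\bf Theorem \ref{moments}:} {\em Let $x_j=\omega^{\sigma_j}/\omega$ for
$j=1,\ldots,n$. If the orders of these functions at the zeros of
$\omega$ make $x_1\cdots x_n$ integrable, then
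$I(x_1\cdots x_n)^2/\prod_j I(x_j^2)$ is constant along the
Teichm\"uller curve.}
\par\smallskip
When all zeros are simple, every cubic monomial is integrable. Passing
to the cusps we find that the number
$$ \frac{\bigl(\sum_e \mu_e\,\sigma(w_e)^3/w_e\bigr)^2\,\sum_e\mu_e w_e^2}
{\bigl(\sum_e\mu_e\,\sigma(w_e)^2\bigr)^3}, $$
formed from the moduli $\mu_e$ and circumferences $w_e\in K$ of the
cylinders, is the same in all periodic directions (Corollary
\ref{cusps}). The equations of \cite{Mc06}, \cite{BM12} and \cite{BHM16}
concern a single cusp, whereas these compare any two.

In the minimal stratum $\Omega M_g(2g-2)$ the torsion condition on the
zeros is empty. Nevertheless M\"oller's theorem on the Mordell-Weil group
has a concrete consequence there. The following is the one-zero case of
a statement for all strata.
\par\smallskip
{\bf Theorem \ref{arealaw}:} {\em On an algebraically primitive Veech
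surface of area one in $\Omega M_g(2g-2)$, every integral $2$-chain
bounded by midlines of cylinders, in arbitrary directions, has integer area.}
\par\smallskip
These results fall short of a classification. The finiteness statements
use \cite{EFW18} and \cite{EMM15}, and they are neither effective nor
uniform in $g$. A classification of algebraically primitive curves in
hyperelliptic components is given by Lee (\cite{Le26a}, \cite{Le26b}).
Corollary \ref{principal} would also follow from a classification of the
rank two orbit closures in the principal stratum. For $g=3$ this is
\cite{AN20}. The recent preprint \cite{Con26} treats higher rank orbit
closures in certain strata of quadratic differentials. We have not
checked whether it gives another route to the corollary.

\par\medskip
{\bf Contents.}\newline
Section \ref{eigen} collects what we need about eigenforms and computes
the limits of their moments at a cusp. Section \ref{law} proves the
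conservation law. The proof applies the Picard-Fuchs operator to abelian
integrals, in the spirit of Manin's theorem of the kernel. Section
\ref{flat} translates the law into flat geometry, and Section
\ref{families} applies it to infinite families. Section \ref{area}
contains the area law and a formula for the Euler characteristic. It does
not depend on Sections \ref{law}--\ref{families}.

\par\medskip
{\bf Some notation.}\newline
We scale $\omega^0=ds+i\,dy$ to have area one and put $dA=ds\wedge dy$.
For $\tau\in\HH$, the surface $X^\tau$ is $X^0$ with the flat coordinate
$z=s+\tau y$ and the form $\omega=dz$. We put $I(F)=\int_{X^0}F\,dA$. The
set of zeros is $Z$, and $d_P=\ord_P(\omega)+1$ for $P\in Z$. Dots denote
derivatives in $\tau$.

\section{Eigenforms and their limits} \label{eigen}

{\bf The family over a Teichm\"uller curve.}\newline
Fix a torsion-free subgroup $\Gamma$ of finite index in the affine group
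that fixes every zero and whose parabolic elements are multitwists. Let
$f:X\to C=\HH/\Gamma$ be the associated family, with stable model
$\ol X\to\ol C$. The pullback of $X$ to $\HH$ is $X^0\times\HH$. Away from
the zeros it has holomorphic charts $(z,\tau)$, with transition maps
$$ (z,\tau)\mapsto(z+a+b\tau,\tau),\qquad a,b\in\RR. \eqno(1)$$
Near a zero $P$ it has a chart $(t,\tau)$ with $t^{d_P}=z$. We use the
following known facts.

\begin{itemize}
\item[(F1)] (\cite{Mo06a}) The field $K$ is totally real. The variation of
Hodge structures (VHS) $R^1f_*\RR$ contains an orthogonal sum of
Galois conjugate rank two sub-VHS $\LL^\sigma$, one for each embedding
$\sigma$. Here $\LL^{\rm id}=\langle ds,dy\rangle$. The sum defines a factor
of $\Jac(X/C)$ with real multiplication by $K$.
\item[(F2)] (\cite{Mo06b}) This factor has finite Mordell-Weil group. In
particular, differences of zeros are torsion sections of it.
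\item[(F3)] (\cite{Ma75}, see also \cite{BM12}) The fibre over a cusp arises
by pinching the core curves $\gamma_e$ of the cylinders in the
corresponding direction. The form $\omega$ extends to a section of the
relative dualizing sheaf with divisor $\sum_P(d_P-1)P$. The sections $P$ are
disjoint from each other and from the nodes. The residues of $\omega$
are proportional to the circumferences $w_e$.
\end{itemize}

Let $\LL'$ be any real sub-VHS of rank two, and let
$\cL'$ be the extension of its $(1,0)$-part to $\ol C$. A local generator
$\eta$ of $\cL'$ is an {\em eigenform}, and the function $x=\eta/\omega$ is its
{\em slope}. For $P\in Z$ we put
$$ \nu_P(\LL')=\frac{\ord_P(\eta)+1}{d_P},$$
where the order is taken on a generic fibre. Thus $x=O(|z|^{\nu_P-1})$
near $P$. We abbreviate $\nu_P(\LL^\sigma)$ to $\nu_P(\sigma)$. The number
$\lambda_\sigma=\deg\cL^\sigma/\deg\cL^{\rm id}$ is the Lyapunov exponent
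of $\LL^\sigma$ (\cite{BoM10}). The next lemma is the standard estimate
behind \cite{YZ13}.

\begin{Lemma} \label{order}
We have $\nu_P(\sigma)\geq\max(1/d_P,\lambda_\sigma)$.
\end{Lemma}

{\bf Proof:} The first bound is clear. Let $N$ be the conormal bundle of
the section $P$ over $\ol C$. Leading coefficients along $P$ give an
isomorphism $\cL^{\rm id}\to N^{d_P}$, by (F3), and a non-zero map
$\cL^\sigma\to N^{\nu_Pd_P}$. Now compare degrees. \hfill$\Box$

\begin{Defi}
Let $x_j$ be slopes of $\LL'_j$ for $j=1,\ldots,n$, with repetitions allowed.
The monomial $x_1\cdots x_n$ is {\em integrable} if
$\sum_j(1-\nu_P(\LL'_j))<2$ for every $P\in Z$.
\end{Defi}

Monomials of degree at most two are always integrable. By Lemma
\ref{order}, so is every cubic monomial in the slopes of the $\LL^\sigma$ if
all zeros are simple. The power $(\omega^\sigma/\omega)^n$ is integrable if
$\lambda_\sigma>1-2/n$.

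\par\medskip
{\bf Limits at a cusp.}\newline
Suppose the horizontal direction is periodic, with cylinders of
circumference $w_e$, modulus $\mu_e$ and area $a_e=\mu_ew_e^2$.

\begin{Lemma} \label{limit}
Suppose that for each $j$ the core curves $\gamma_e$ do not all vanish on
$\LL'_j$. Then their restrictions to $\LL'_j$ are real multiples
$\rho_{j,e}$ of a single linear form. For suitable generators of the
$\cL'_j$ at the cusp, an integrable monomial satisfies
$$ \lim_{\tau\to i\infty}I(x_1\cdots x_n)=\sum_e a_e\prod_j
\frac{\rho_{j,e}}{w_e}.$$
If $\LL'_j=\LL^\sigma$ and the $w_e$ are rescaled to lie in $K$, we may take
$\rho_{j,e}=\sigma(w_e)$.
\end{Lemma}

{\bf Proof:} Let $N$ be the logarithm of the monodromy at the cusp. Up to a
constant, $\langle v,Nv\rangle=\sum_e\mu_e\,v(\gamma_e)^2$. Hence $N$ is non-zero
and nilpotent on $\LL'_j$, and all $\gamma_e$ vanish on its kernel there. This
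proves the first claim. The limit Hodge line of $\LL'_j$ differs from
$\ker N$. So a generator of $\cL'_j$ has residues $\rho_{j,e}$ after scaling.
On $\LL^{\rm id}$ the forms $\gamma_e$ have the same ratios as the $w_e$, and Galois
conjugation gives the last claim.

By (F3), near the cusp $x_j$ is meromorphic on $\ol X$ with poles only along
the zeros. Its value at the $e$-th node is $\rho_{j,e}/w_e$. Put
$F=x_1\cdots x_n$ and $\tau=iT$. On flat discs of a fixed small radius around
the zeros we have $|F|\leq c|z|^{\delta-2}$, with $c,\delta>0$ independent
of $T$. Since $dA$ is the Euclidean area divided by $T$, these discs
contribute $O(1/T)$. Elsewhere $F$ is uniformly bounded, and each interior
point of the $e$-th cylinder converges to the $e$-th node. Dominated
convergence finishes the proof. \hfill$\Box$

\par\smallskip
In particular $I(x^2)$ is not identically zero for a slope $x$ of $\LL^\sigma$.

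\section{The conservation law} \label{law}

\begin{Thm} \label{moments}
Let $x_j$ be a slope of $\LL^{\sigma_j}$ for $j=1,\ldots,n$, and suppose that
$x_1\cdots x_n$ is integrable. Then
$$ \frac{I(x_1\cdots x_n)^2}{I(x_1^2)\cdots I(x_n^2)} $$
is independent of $\tau$.
\end{Thm}

The quotient does not change if an eigenform is multiplied by a function
of $\tau$. We use this freedom as follows.

The system $\LL^{\sigma_j}$ has non-trivial unipotent monodromy, so its
period map is not constant. On a suitable disc $U\subset\HH$ an eigenform
$\eta_j$ and its Gauss-Manin derivative $\nabla\eta_j$ therefore form a
basis. Write $\nabla^2\eta_j=p\nabla\eta_j+q\eta_j$ and multiply $\eta_j$ by
$\exp(-\frac12\int p\,d\tau)$. All periods $\pi$ of $\eta_j$ then satisfy an
equation
$$ \ddot\pi+S_j\pi=0 \eqno(2)$$
with $S_j$ holomorphic on $U$. By (F2), the integral of $\eta_j$ along a path
between two zeros is a rational combination of periods, with constant
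coefficients. So it satisfies (2) as well.

\begin{Lemma} \label{key}
Let $F=x_1\cdots x_n$, with the $\eta_j$ normalised as above. There is a
holomorphic function $G$ on $(X^0\sms Z)\times U$ such that
\begin{itemize}
\item[i)] $\frac{d^2}{d\tau^2}\int_\gamma F\omega=\int_\gamma G\omega$ for
every closed curve $\gamma$ in $X^0\sms Z$;
\item[ii)] near $P\in Z$ we have $G=O(|z|^{-\kappa})$, where
$\kappa=\sum_j(1-\nu_P(\sigma_j))$.
\end{itemize}
\end{Lemma}

{\bf Proof:} Let $u_j(z,\tau)$ be the multivalued integral of $\eta_j$,
starting at a zero. Thus $x_j=\partial_zu_j$. With derivatives taken in a
chart $(z,\tau)$, put
$$ A_j=\partial_z^2u_j,\qquad B_j=\partial_z\partial_\tau u_j,\qquad
C_j=\partial_\tau^2u_j+S_ju_j.$$
Two branches of $u_j$, even if they start at different zeros, differ by a
solution of (2). So these three functions do not depend on the branch. They do
depend on the chart. If primes refer to the chart $z'=z+a+b\tau$, then
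$$ A_j=A_j',\qquad B_j=B_j'+bA_j',\qquad C_j=C_j'+2bB_j'+b^2A_j'. \eqno(3)$$
This is the transformation rule of a binary quadratic form. Hence the mixed
discriminants
$$ \Psi_{jk}=B_jB_k-\tfrac12(A_jC_k+A_kC_j) $$
are well-defined functions on $(X^0\sms Z)\times U$. Let $F_j$ and $F_{jk}$
denote the partial derivatives of $F$ as a polynomial in $x_1,\ldots,x_n$, and
define
$$ G=\sum_{j,k}F_{jk}\Psi_{jk}-\sum_jS_jx_jF_j.$$

We have $\partial_zx_j=A_j$, $\partial_\tau x_j=B_j$ and
$\partial_\tau^2x_j=\partial_zC_j-S_jx_j$. Therefore
$$ \partial_\tau^2F=\sum_{j,k}F_{jk}B_jB_k+\sum_jF_j(\partial_zC_j-S_jx_j)
=G+\partial_z\Bigl(\sum_jF_jC_j\Bigr). \eqno(4)$$
Pass to the universal cover of $X^0\sms Z$, where $z$ is globally defined.
Choose a holomorphic function $V(z,\tau)$ with $\partial_zV=F$, and put
$$W=\partial_\tau^2V-\sum_jF_jC_j.$$
By (4), $\partial_zW=G$.

The deck transformation $\gamma$ acts as in (1). It satisfies
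$V\circ\gamma=V+\Pi$, where $\Pi(\tau)=\int_\gamma F\omega$. Differentiating
twice in $\tau$ at fixed $z$, and using (3), we obtain
\begin{align*}
\partial_\tau^2V+\ddot\Pi&=\bigl(\partial_\tau^2V+2b\,\partial_\tau F
+b^2\,\partial_zF\bigr)\circ\gamma,\\
\sum_jF_jC_j&=\Bigl(\sum_jF_jC_j+2b\,\partial_\tau F
+b^2\,\partial_zF\Bigr)\circ\gamma.
\end{align*}
Subtracting gives $W\circ\gamma=W+\ddot\Pi$, which is i).

For ii) use the chart centred at $P$ and the branch of $u_j$ that
vanishes along $P$. With $\nu_j=\nu_P(\sigma_j)$ we have
$$u_j=\sum_{l\geq\nu_jd_P}c_l(\tau)\,z^{l/d_P}.$$
Hence $A_j$, $B_j$ and $C_j$ are $O(|z|^{\nu_j-2})$, $O(|z|^{\nu_j-1})$ and
$O(|z|^{\nu_j})$ respectively. So $\Psi_{jk}=O(|z|^{\nu_j+\nu_k-2})$, which is the
bound satisfied by $x_jx_k$. \hfill$\Box$

\par\smallskip
The torsion condition is essential for ii). Without it $C_j$ need not
vanish at all zeros.

\par\smallskip
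{\bf Proof of the theorem:} The classes of $ds$ and $dy$ lie in
$H^1(X^0,Z;\RR)=H^1_c(X^0\sms Z,\RR)$ and do not depend on $\tau$. Let $H$ be
holomorphic on $X^\tau\sms Z$ and $O(|z|^{\delta-2})$ near $Z$, for some
$\delta>0$. We claim that the pairing of $H^1(X^0\sms Z)$ with
$H^1_c(X^0\sms Z)$ gives
$$ \langle H\omega,dy\rangle=I(H),\qquad
\langle H\omega,ds\rangle=-\tau I(H). \eqno(5)$$
Indeed, a compactly supported representative of $dy$ is
$dy-\sum_Pd(\chi_Py)$, where $\chi_P$ is a cut-off function and $y(P)=0$. The
correction terms contribute the limit of $\oint yH\omega$ over circles of radius
$r\to0$. These integrals are $O(r^\delta)$. The same holds for $ds$. Since
$\omega\wedge dy=dA$ and $\omega\wedge ds=-\tau\,dA$, the claim follows.

The left hand sides in (5) are fixed linear combinations of periods of $H\omega$. In
particular $I(F)$ is holomorphic in $\tau$. By integrability and Lemma \ref{key} ii),
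we may apply (5) to both $F$ and $G$. Lemma \ref{key} i) then gives
$$ \frac{d^2}{d\tau^2}I(F)=I(G),\qquad
\frac{d^2}{d\tau^2}\bigl(\tau I(F)\bigr)=\tau I(G).$$
These two equations force $\frac{d}{d\tau}I(F)=0$.

The same argument applies to each $x_j^2$. So the quotient in the theorem,
which is meromorphic on $\HH$, is constant on $U$ and hence everywhere.
\hfill$\Box$

\section{Equations between periodic directions} \label{flat}

\begin{Cor} \label{cusps}
Suppose that $\sum_{j=1}^n(1-\nu_P(\sigma_j))<2$ for every zero $P$. In a
periodic direction, scale the circumferences $w_e$ to lie in $K$. Then
$$ \frac{\Bigl(\sum_e\mu_e\,w_e^{2-n}\prod_j\sigma_j(w_e)\Bigr)^2
\Bigl(\sum_e\mu_ew_e^2\Bigr)^{n-2}}{\prod_j\sum_e\mu_e\,\sigma_j(w_e)^2} \eqno(6)$$
is independent of the direction. The hypothesis holds if $n=3$ and all
zeros are simple. It also holds if $\sum_j(1-\lambda_{\sigma_j})<2$.
\end{Cor}

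{\bf Proof:} By Lemma \ref{limit}, (6) is the limit at the corresponding cusp
of the constant in Theorem \ref{moments}. The last two claims follow from
Lemma \ref{order}. \hfill$\Box$

\par\smallskip
Take $n=3$ and all $\sigma_j=\sigma\neq{\rm id}$. Then (6) is the square of the
skewness of the random variable that takes the value $\sigma(w_e)/w_e$ with
probability $a_e$. This variable has mean zero, because
$I(x)=0$ by the orthogonality of $\LL^\sigma$ and $\LL^{\rm id}$.
A non-zero variable of mean zero that takes two values, with probabilities $a$ and $1-a$, has
squared skewness
$$ \frac{(1-2a)^2}{a(1-a)}. \eqno(7)$$

{\bf Examples:} i) Let $\phi$ be the golden ratio. The two cusps of the regular
decagon have
$$ w=(\phi,1),\ \mu=(1,1)\qquad\text{and}\qquad
w=(\phi^2,\phi,1),\ \mu=(1,2,1).$$
In both cases (6) equals $1$.
\newline
ii) In $\Omega M_2(2)$ we have $\nu_P(\sigma)=1/3$, so $x^3$ just fails to be
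integrable. The conclusion fails too. For the prototype $(a,b,c,e)$ of
\cite{Mc05} the value of (7) is $e^2/bc$. On the connected curve of
discriminant $13$ it takes the values $1/3$ and $9$.

\section{Infinite families} \label{families}

Let $\cM$ be a $\GL_2^+(\RR)$-orbit closure, and let $p$ be the projection from
relative to absolute cohomology. The space $p(T\cM)$ is symplectic
(\cite{AEM17}). Half its dimension is the {\em rank} of $\cM$. We need three
further results.

\begin{itemize}
\item[(E1)] (\cite{EFW18} Thm.\ 1.5) In each genus there are finitely many
orbit closures $\cM$ of rank two and dimension four, defined over $\QQ$, with
the following property. All but finitely many non-arithmetic Teichm\"uller
curves have quadratic trace field and are generated by a point of one of them.
\item[(E2)] (\cite{EMM15}) A sequence of distinct closed orbits in a stratum has a subsequence
that lies in, and equidistributes in, an orbit closure of larger dimension.
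\item[(E3)] (\cite{Wr15} Thms.\ 1.10 and 5.1) An orbit closure $\cM$ of rank $k$
contains a horizontally periodic surface whose core curves span a
$k$-dimensional subspace of $T^*\cM$. Call cylinders equivalent if their core
curves are proportional in $T^*\cM$. Then each equivalence class can be sheared or
stretched without leaving $\cM$.
\end{itemize}

\begin{Thm} \label{finite}
In each genus, all but finitely many non-arithmetic Teichm\"uller curves have
quadratic trace field and a zero $P$ with $\nu_P(\sigma)\leq1/3$, where $\sigma$
is the non-trivial embedding. For these curves $\lambda_\sigma\leq1/3$.
\end{Thm}

{\bf Proof:} The last claim follows from Lemma \ref{order}. Suppose the first is
false. By (E1), some $\cM$ as above contains infinitely many closed orbits $O_i$
with quadratic trace field on which $\nu_P(\sigma)>1/3$ for all $P$. We work on
the normalisation of $\cM$ and, locally, with level structures.

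The map $p$ is injective on $T\cM$. A smaller orbit closure in $\cM$ thus has a
symplectic tangent space of dimension two, and so it is a closed orbit. By (E2) we may
assume that the $O_i$ equidistribute in $\cM$.

\par\smallskip
{\em Step 1: The skewness is constant on $\cM$.}
Let $\LL'$ be the symplectic complement of
$\langle{\rm Re}\,\omega,{\rm Im}\,\omega\rangle$ in the real points of $p(T\cM)$. Since
$p(T\cM)$ is rational, it contains $\LL^\sigma$ over $O_i$. Hence
$\LL'=\LL^\sigma$ there.

Consider the set of points of $\cM$ at which $\LL'_\CC$ contains a non-zero
holomorphic form $\eta$ with
$$3(\ord_P\eta+1)>d_P\quad\text{for all }P\in Z.$$
This set is closed and contains every $O_i$, so it is all of $\cM$. The form
$\eta$ is unique up to scale, because $\eta$ and $\ol\eta$ span $\LL'_\CC$. It
therefore varies continuously.

Put $x=\eta/\omega$. The bound $x^3=O(|z|^{\delta-2})$ holds locally uniformly on
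$\cM$. Hence
$$ \varsigma=I(x^3)^2/I(x^2)^3 $$
is a continuous function on the open set where $I(x^2)\neq0$. By Theorem
\ref{moments} it is constant on each $O_i$. Any two non-empty open subsets of
$\cM$ both meet $O_i$ for large $i$. So $\varsigma$ is constant.

\par\smallskip
{\em Step 2: A direction with two classes of cylinders.}
Take a surface as in (E3), with $k=2$. It has at least two classes of horizontal
cylinders. The tangent vectors given by shearing the different classes are
linearly independent. They are also mutually orthogonal, since the core curves are
disjoint. As $T\cM$ is symplectic of dimension four, there are exactly two classes.

The nearby points of $\cM$ on which all horizontal saddle connections stay
horizontal form an open subset of a rational linear subspace in period
coordinates. They have the same cylinders and the same two classes. Square-tiled
surfaces are dense among them. Let $a$ be the fraction of the area that lies in the
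first class. Stretching that class changes $a$. So $a$ takes infinitely many values on
these square-tiled surfaces.

\par\smallskip
{\em Step 3: The contradiction.}
By Step 1, $\LL'$ is a sub-VHS with $x^3$ integrable over the Teichm\"uller curve of
such a square-tiled surface. The horizontal core curves span a plane in
$T^*\cM$. They span only a line in the dual of
$\langle{\rm Re}\,\omega,{\rm Im}\,\omega\rangle$. So they do not all vanish on $\LL'$,
and Lemma \ref{limit} applies.

Equivalent core curves are proportional on $T\cM$. Hence $\rho_e/w_e$ depends only
on the class of $e$. The resulting two-valued variable is not zero, and it has
mean zero since $I(x)=0$. Thus $I(x^2)\neq0$ near the cusp, and $\varsigma$ tends to
the value (7). The function (7) takes each value at most twice. By Step 2, $\varsigma$
is not constant, which contradicts Step 1. \hfill$\Box$

\begin{Cor} \label{principal}
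For every $g\geq2$ the stratum $\Omega M_g(1,\ldots,1)$ contains only finitely many
non-arithmetic Teichm\"uller curves.
\end{Cor}

{\bf Proof:} At a simple zero we have $\nu_P(\sigma)\geq1/2$. \hfill$\Box$

\section{The area law} \label{area}

In this section $(X^0,\omega^0)$ is algebraically primitive. We fix a zero $D$
and put $d=d_D$. We apply (F2) to the sections obtained by restricting line bundles
from the Jacobian to the curve. These are the Chow-Heegner points of
\cite{DRS12}. Their topological counterparts are the flux and Calabi invariants of
area-preserving maps (see \cite{KM05}).

\par\medskip
{\bf The current through a cylinder.}\newline
Cut $X^0$ along the oriented midlines $\gamma_e$ of the cylinders in a periodic
direction, and call the pieces $R_v$. By Kirchhoff's theorem there are unique numbers
$j_e=j(\gamma_e)$ such that
\begin{itemize}
\item[(K1)] the signed sum of the $j_e$ over $\partial R_v$ is $\area(R_v)-1$ if
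$D\in R_v$, and $\area(R_v)$ otherwise;
\item[(K2)] the numbers $\mu_ej_e$ are the jumps across the $\gamma_e$ of a
function of $v$.
\end{itemize}
If $D$ is the only zero, there is only one piece, and all $j_e$ vanish.

\begin{Thm} \label{arealaw}
There is a one-form $\theta$ on $X^0\sms Z$ with $d\theta=dA$ such that
$\int_\gamma\theta=j(\gamma)$ for the midline $\gamma$ of every cylinder. If a
$2$-chain $\Sigma$ is bounded by a combination $\sum n_i\gamma_i$ of midlines, in
any directions, then
$$ \area(\Sigma)={\rm mult}_D(\Sigma)+\sum n_i\,j(\gamma_i).$$
\end{Thm}

{\bf Proof:} Embed $\iota:X\to\Jac(X/C)$ using $D$. An endomorphism $T\in K$ of the
Jacobian is self-adjoint and defines a symmetric line bundle $N_T$. Since $C$ is
not compact, a class in $H^2(\Jac(X/C),\RR)$ that is invariant under $-1$ is
determined by its restriction to a fibre. Hence $c_1(N_T)$ is represented by a form
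$\beta_T$ that is constant in the flat real coordinates on the fibres. It depends
linearly on $T$.

Let $k_T=\int_{X^0}\iota^*\beta_T$. The bundle $\iota^*N_T(-k_TD)$ has degree zero on
the fibres. It is therefore a section of $\Jac(X/C)$, and this section is torsion by (F2). So a
power of the bundle comes from $C$, and
$$ [\iota^*\beta_T]=k_T\,[D]\quad\text{in }H^2(X,\RR).$$
By linearity this holds for all $T\in K\otimes\RR$. Take for $T$ the projector onto
$\LL^{\rm id}$. The flat coordinates of $\iota$ dual to $\LL^{\rm id}$ are
$s$ and $y$, because $\int_D^{Q}\omega=s(Q)+\tau y(Q)$. So $\iota^*\beta_T$ is a non-zero
multiple of the form $ds\wedge dy$ on $(X^0\times\HH)/\Gamma$. This form is thus
exact on $X\sms D$.

Let $\theta$ be the restriction of a primitive to $X^0$. If $c$ is a loop in
$X^0\sms Z$ and $\varphi\in\Gamma$, then $ds\wedge dy$ vanishes on the product of $c$ with a
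path from $i$ to $\varphi(i)$. By Stokes' theorem $\theta$ has the same integral over
$c$ and over $\varphi(c)$. Hence
$$ \varphi^*\theta-\theta=dh_\varphi \eqno(8)$$
for a function $h_\varphi$ on $X^0\sms Z$. Again by Stokes' theorem, the integral of
$\theta$ over a shrinking circle tends to $-1$ at $D$ and to $0$ at the other zeros.
After adding an exact form we may therefore assume that
$$ \theta=\tfrac12(s\,dy-y\,ds)-\frac{d\alpha}{2\pi d}\quad\text{near }D,
\qquad\theta=\tfrac12(s\,dy-y\,ds)\quad\text{near }Z\sms\{D\},$$
where $\alpha$ is the angle at $D$. Then $h_\varphi$ is constant near $Z\sms\{D\}$.
Given a lift $\tilde\varphi$ of the action of $\varphi$ to $\alpha\in\RR$, we fix
the constant of integration by
$$h_\varphi=-\frac{\tilde\varphi(\alpha)-\alpha}{2\pi d}\quad\text{near }D.$$

Now fix a periodic direction, say the horizontal one, and put
$j_e=\int_{\gamma_e}\theta$. Stokes' theorem gives (K1). Let $\varphi\in\Gamma$ be a
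multitwist in this direction, with twist numbers $m_e>0$. Lift it so that it fixes the
horizontal rays at $D$. It is the identity on the horizontal saddle connections. So
$h_\varphi$ has a constant value $h_v$ on the saddle connections in $R_v$, and $h_v=0$ if
$D\in R_v$.

On a cylinder $\RR/w\mathbb{Z}\times(-l/2,l/2)$ we have
$\varphi(s,y)=(s+b(y+l/2),y)$ with $bl=mw$. The integral of $\theta$ over the
circle at height $y$ is $j-wy$. By (8), the mean $\ol h(y)$ of $h_\varphi$ over this
circle satisfies
$$ \ol h'(y)=\frac bw\,(j-wy). \eqno(9)$$
Hence $h_{\rm top}-h_{\rm bottom}=mj$. The $m_e$ are proportional to the $\mu_e$, so
(K2) holds. The formula for $\area(\Sigma)$ follows by Stokes' theorem. \hfill$\Box$

\begin{Cor} \label{euler}
For each cusp $c$ of $C$ let $m_e>0$ be the twist numbers of a generator of its
stabiliser in $\Gamma$. Then
$$ \sum_c\sum_em_e\Bigl(\frac{a_e^2}{12}+j_e^2\Bigr)=\frac{|\chi(C)|}{2d}.$$
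\end{Cor}

{\bf Proof:} We have $h_{\varphi\psi}=h_\varphi\circ\psi+h_\psi$, so
$\Cal(\tilde\varphi)=I(h_\varphi)$ is a homomorphism. For a multitwist, integrating
(9) and using (K1) gives
$$ \Cal(\tilde\varphi)=\sum_e\frac{m_ea_e^2}{12}+\sum_vh_v\,\area(R_v)
=\sum_em_e\Bigl(\frac{a_e^2}{12}+j_e^2\Bigr).$$
In $\Gamma$ the product of suitable cusp generators equals a product of commutators.
The Euler number of a Fuchsian group is $\pm\chi(C)$. So after lifting, the two products
differ by the translation $\alpha\mapsto\alpha\pm\pi\chi(C)$. On this translation
$\Cal$ takes the value $\mp\chi(C)/2d$. The sign is fixed by positivity. \hfill$\Box$

\par\smallskip
The contribution of a cusp lies in $K$, so the rationality of the sum is
already a restriction.

\par\smallskip
{\bf Example:} Both sides are multiplicative in finite covers, so we can test the
formula on a full Veech group. The $E_8$-surface in $\Omega M_4(6)$ has Veech group
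$\Delta(15,\infty,\infty)$. At its two cusps all $m_e$ equal one, and $\sum a_e^2$ is
approximately $0.489$ and $0.311$. The corollary says that the two values add up to exactly $4/5$.

\begin{Cor}
On an algebraically primitive Veech surface of area one in $\Omega M_g(2g-2)$, all
Galois conjugates of the area of a triangle of saddle connections lie in $(-2,2)$.
\end{Cor}

{\bf Proof:} In a periodic direction the core curves span a non-zero $K$-invariant subspace of
$H_1(X^0,\QQ)$, which must have dimension $g$. So the complement of the midlines is
a planar surface. An oriented saddle connection $\ell$ in this direction separates it. Let
$L(\ell)$ be the area to the left of $\ell$, and let $\psi(\ell)$ be the angle of that part
at $D$.

The areas $a_e$ are totally positive elements of $K$ with sum one, and $L(\ell)$ is
a sum of some of the $2g$ half-cylinder areas. So all conjugates of $L(\ell)$ lie in $(0,1)$.

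Since all $j_e$ vanish, Stokes' theorem gives
$\int_\ell\theta=L(\ell)-\psi(\ell)/2\pi d$. For a triangle with
positively oriented sides $\ell_1,\ell_2,\ell_3$ it gives
$$ \area=\sum_i\int_{\ell_i}\theta+\frac{\pi}{2\pi d}
=\sum_iL(\ell_i)-\frac{\sum_i\psi(\ell_i)-\pi}{2\pi d}.$$
Modulo $2\pi d$, the sum of the $\psi(\ell_i)$ is the sum $\pi$ of the three corner
angles. Since $\pi\leq\psi(\ell_i)<2\pi d$, the last fraction equals $1$ or $2$.
\hfill$\Box$

\end{document}
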